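\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Resolvent bounds for almost every obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\geq 2$, be the connected exterior of a smooth compact obstacle, with no assumption on trapped rays. We bound the cutoff Dirichlet resolvent, at all high frequencies, for almost every member of an explicit family of small perturbations of $\Omega$. The bound is polynomial for perturbations of finite smoothness, and as close to polynomial as one wishes for suitable $C^\infty$ perturbations. For these obstacles there are only finitely many exponentially narrow resonances, and Burq's exponential bound and logarithmic decay rate are far from sharp. The proof rests on lower bounds for eigenvalue gaps and for normal derivatives of eigenfunctions in almost every bounded domain.
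\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a connected open set with compact $C^\infty$ boundary $Y$ and outward unit normal $\nu$. We call $\Omega$ an \emph{exterior domain} if the obstacle $\R^n\setminus\Omega$ is compact. In that case, let
\[
R(\lambda):=(-\Delta-\lambda^2)^{-1},\qquad \Im\lambda>0,
\]
be the resolvent of the Dirichlet Laplacian on $\Omega$. For $\chi\in C_c^\infty(\R^n)$, the operator $\chi R(\lambda)\chi$ continues meromorphically to $\Re\lambda>0$. Its poles there are called \emph{resonances}, and none of them is real (see for example \cite{DZ}).

The growth of $\chi R(\lambda)\chi$ along the real axis governs the widths of resonances and the decay of waves. It is polynomial in the absence of trapping, and for some kinds of unstable trapping \cite{Ik,DZ}. For arbitrary smooth obstacles, Burq \cite{Bu} proved that
\begin{equation}\label{burq}
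\|\chi R(\lambda)\chi\|_{L^2\to L^2}\leq Ce^{C\lambda},\qquad\lambda\geq1,
\end{equation}
that resonances stay an exponentially small distance away from the real axis, and that local energy decays logarithmically in time. The estimate \eqref{burq} is attained by obstacles with an elliptical cavity \cite{BCGLL}. More generally, stable periodic rays produce very accurate quasimodes \cite{Ra,CP}, and hence resonances close to the real axis \cite{TZ,St}. If no regularity is assumed, the growth can be arbitrarily fast \cite{CS}. In the other direction, Lafontaine, Spence and Wunsch \cite{LSW} showed that a polynomial bound always holds once a set of frequencies of small measure is removed. The narrow resonances sit below the removed set, so their theorem does not constrain the widths.

In this article we keep all the frequencies and ask whether exponential behaviour is typical among obstacles with stable trapping. We show that it is not. To our knowledge, no improvement of \eqref{burq} valid at all frequencies was known even for a dense set of smooth obstacles.

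To describe the perturbations, choose on each component $Y_a$ of $Y$ a real orthonormal basis $e_{a,1},e_{a,2},\dots$ of Laplace eigenfunctions, in order of increasing eigenvalue, and extend these functions by zero to $Y$. We write $\alpha=(a,j)$ and $|\alpha|=j$. Call a function $s:[1,\infty)\to[10,\infty)$ \emph{admissible} if it is nondecreasing and
\begin{equation}\label{adm}
s(x^2)\leq s(x)+1,\qquad x\geq 1.
\end{equation}
Let $\xi=(\xi_\alpha)$ be independent random variables, uniformly distributed in $[-1,1]$, and put
\begin{equation}\label{random}
g_\xi:=\sum_\alpha\sigma_\alpha\xi_\alpha e_\alpha,\qquad \sigma_\alpha:=\ep|\alpha|^{-s(|\alpha|)}.
\end{equation}
For $Q\subset Y$, set $Q_\xi:=\{y+g_\xi(y)\nu(y):y\in Q\}$. When $\ep$ is small, $Y_\xi$ bounds a perturbation $\Omega_\xi$ of $\Omega$. It is of class $C^m$ if $s(x)\geq m+3$ for large $x$, and so of class $C^\infty$ if $s$ is unbounded. Our estimates are expressed in terms of
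\[
M_C(\lambda):=\lambda^{s(\lambda)^C}.
\]
If $s$ is constant, this is a power of $\lambda$. In all cases \eqref{adm} gives $s(\lambda)=O(\log\log\lambda)$.

We begin with bounded domains. Let $\lambda_1^2\le\lambda_2^2\le\cdots$ be the Dirichlet eigenvalues of $\Omega_\xi$, with real, $L^2$-normalized eigenfunctions $\phi_k$. On a fixed domain, Carleman estimates bound $\partial_\nu\phi_k$ from below by $e^{-C\lambda_k}$ in $L^2$ of any open piece of the boundary \cite{LR}. On almost every domain much more is true.

\begin{theo}\label{t1}
Let $\Omega$ be bounded. There is $\ep_0>0$ with the following property. For $0<\ep\le\ep_0$, $s$ admissible, and $Q\subset Y$ open and nonempty, there is $C>0$ such that, for almost every $\xi$ and all $k\geq k_0(\xi)$,
\[
\lambda_{k+1}^2-\lambda_k^2\geq M_C(\lambda_k)^{-1},\qquad
\|\partial_\nu\phi_k\|_{L^2(Q_\xi)}\geq M_C(\lambda_k)^{-1}.
\]
\end{theo}

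Our main result transfers these bounds to the exterior problem. We write $R_\xi(\lambda)$ for the resolvent on $\Omega_\xi$.

\begin{theo}\label{t2}
Let $\Omega$ be an exterior domain. There is $\ep_0>0$ with the following property. For $0<\ep\le\ep_0$ and $s$ admissible, there is $C>0$ such that, for almost every $\xi$ and every $\chi\in C_c^\infty(\R^n)$, there is $A>0$ with
\[
\|\chi R_\xi(\lambda)\chi\|_{L^2\to L^2}\leq A\,M_C(\lambda)\qquad\text{for all }\lambda\geq1.
\]
\end{theo}

\begin{rem}
Taking $s$ constant and letting $\ep\to0$, we see that for each $m\ge6$ every smooth obstacle is a $C^m$ limit of $C^m$ obstacles whose cutoff resolvents are polynomially bounded. Given any function $\omega(\lambda)\to\infty$, one can also choose an unbounded admissible $s$ with $s\leq\log\omega$ for large arguments. Hence the smooth obstacles satisfying
\[
\|\chi R(\lambda)\chi\|_{L^2\to L^2}=O(\lambda^{\omega(\lambda)})
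\]
are dense, in the $C^\infty$ topology, among smooth obstacles with connected exterior.
\end{rem}

The examples in Sections \ref{annulus} and \ref{ellipse} show that the exceptional sets of $\xi$ can be nonempty. The example in Section \ref{mirrors} shows that, for unbounded $s$, the function $M_C$ in Theorem \ref{t2} cannot be replaced by a power of $\lambda$.

Our last result concerns resonances and the decay of the high frequency part of a wave. Let $B_\xi:=\sqrt{-\Delta}$ on $\Omega_\xi$, and fix $\psi\in C^\infty(\R;[0,1])$ with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$.

\begin{theo}\label{t3}
In the setting of Theorem \ref{t2}, there is $C>0$ such that the following holds for almost every $\xi$. Every resonance $z$ of $\Omega_\xi$ with $\Re z$ sufficiently large satisfies
\[
|\Im z|\geq M_C(\Re z)^{-1}.
\]
Moreover, for every $\chi\in C_c^\infty(\R^n)$ there is $A>0$ such that
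\[
\|\chi e^{itB_\xi}\psi(B_\xi)B_\xi^{-1}\chi\|_{L^2\to L^2}\leq A\,t^{-1/s(t)^{C}},\qquad t\geq2.
\]
\end{theo}

For a general obstacle, the corresponding rate in \cite{Bu} is $1/\log t$.

\begin{rem}
We do not compute $C$, which grows with the number of reflections needed to see the whole boundary from outside. The slow decay of $\sigma_\alpha$ is used in an essential way, and we make no claim about analytic or Gevrey perturbations.
\end{rem}

The mechanism behind these results is familiar in optics, where surface roughness limits the quality of a resonator (see for example \cite{GPI}). Roughness at a point $p$ scatters a little of any mode that is present at $p$ toward every part of the boundary visible from $p$. The difficulty is to exclude cancellation, for every mode, with no control on the billiard flow. We first separate the eigenvalues, so that first order perturbation theory applies. This step is a quantitative form of the generic simplicity theorems of Micheletti and Uhlenbeck \cite{Mi,Uh}; level spacing estimates for random potentials, by a different method, appear in \cite{DE}. We then exclude cancellation by computing the energy flux of a focused beam, and by using the propagation of smallness theorem of Logunov and Malinnikova \cite{LM} on balls whose radius is a logarithmic number of wavelengths.

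\subsection{Organization of the paper}
Section \ref{examples} contains the examples, which are not needed for the proofs. The eigenvalue gaps are estimated in Section \ref{gaps}. In Section \ref{boundary} we pass lower bounds from one piece of the boundary to another and prove Theorem \ref{t1}. Theorem \ref{t2} is deduced in Section \ref{exterior} by enclosing the obstacle in a large, randomly perturbed ball, and Theorem \ref{t3} follows in Section \ref{decay}.

\section{Examples}\label{examples}

\subsection{The annulus}\label{annulus}
Let $\Omega=\{r_0<|x|<1\}\subset\R^2$ and consider the lowest eigenfunction of the form $r^{-1/2}w(r)\cos m\theta$. Its eigenvalue is not simple for $m\ge1$, and $\lambda=m(1+o(1))$ as $m\to\infty$. Fix $r_1\in(r_0,1)$. For large $m$ we have
\[
w''=\Big(\frac{m^2-1/4}{r^2}-\lambda^2\Big)w,\qquad \frac{m^2-1/4}{r^2}-\lambda^2\geq cm^2\quad\text{on }[r_0,r_1].
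\]
Since $w(r_0)=0$, the normalized eigenfunction has $|w'(r_0)|\leq Ce^{-cm}$. Thus both conclusions of Theorem \ref{t1} fail at $\xi=0$ when $Q$ is the inner circle.

\subsection{An elliptical cavity}\label{ellipse}
Suppose that the boundary of a planar obstacle contains two arcs of an ellipse around the ends of its minor axis, and that this axis lies in $\Omega$. Truncated Mathieu functions show that $\|\chi R(\lambda_j)\chi\|\geq e^{c\lambda_j}$ along a sequence $\lambda_j\to\infty$ \cite{BCGLL}. So the conclusion of Theorem \ref{t2} fails at $\xi=0$.

\subsection{Two concave mirrors}\label{mirrors}
More generally, suppose that a segment of length $L$ in a planar exterior domain meets $Y$ orthogonally at both ends. Let $r_1,r_2$ be the radii of curvature there, counted positively for concave mirrors, and assume that
\[
G:=(1-L/r_1)(1-L/r_2)\in(0,1).
\]
The segment is then a stable periodic ray, whose rotation angle $\vartheta$ satisfies $\cos\vartheta=2G-1$. The ray persists under small perturbations $g$ of the boundary, and $G$ is a $C^1$ function of $g\in C^6(Y)$ with nonzero differential. Its derivative in some direction $e_\alpha$ is therefore nonzero. For small $\ep$, it follows that $G$ is strictly monotone in $\xi_\alpha$, and so $\vartheta/\pi$ is almost surely irrational.

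If $s$ is unbounded, the boundary is smooth, and the Gaussian beam construction \cite{Ra} gives compactly supported quasimodes with error $O(\lambda^{-\infty})$. Hence, for almost every $\xi$, the cutoff resolvent is not polynomially bounded.

\section{Lower bounds for eigenvalue gaps}\label{gaps}

In this section and the next, $\Omega$ is bounded. Constants may change from line to line and may depend on $\Omega$, $\ep$, $s$ and the open sets involved, but never on $\xi$, $\alpha$ or $k$. We will use the following consequence of \eqref{adm}:
\begin{equation}\label{spower}
s(x^m)\leq s(x)+1+\log_2m,\qquad x,m\geq1.
\end{equation}

\subsection{Notation for the perturbed domains}
By Weyl's law and Sobolev embedding, $\|e_\alpha\|_{C^m}\leq C_m|\alpha|^{m+1}$, and
\begin{equation}\label{tail}
\sum_{|\alpha|>J}|\langle h,e_\alpha\rangle|^2\leq CJ^{-2/(n-1)}\|h\|_{C^1(Y)}^2,\qquad J\geq1.
\end{equation}
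Extend $e_\alpha\nu$ to a vector field that is constant along normal lines, and multiply it by a fixed cutoff to a collar of $Y$. This gives a smooth vector field $Z_\alpha$ on $\R^n$ with $\|Z_\alpha\|_{C^6}\leq C|\alpha|^7$. Put
\[
\Phi_\xi:=\operatorname{id}+\sum_\alpha\sigma_\alpha\xi_\alpha Z_\alpha .
\]
Since $s\geq10$, we have $\|\Phi_\xi-\operatorname{id}\|_{C^6}=O(\ep)$, uniformly in $s$ and $\xi$. For small $\ep$, $\Phi_\xi$ is a diffeomorphism of $\R^n$ taking $\Omega$ to $\Omega_\xi$. The map $\xi\mapsto\Phi_\xi-\operatorname{id}\in C^6$ is continuous on the compact product of intervals.

Define the unitary map $\cU_\xi u:=|\det D\Phi_\xi|^{1/2}\,u\circ\Phi_\xi$ and the operator
\[
H_\xi:=\cU_\xi(-\Delta)\cU_\xi^{-1},\qquad\text{with domain }H^2(\Omega)\cap H^1_0(\Omega).
\]
The coefficients of $H_\xi$ are holomorphic and uniformly bounded as functions of any single coordinate $t=\xi_\alpha$ in a fixed complex neighbourhood of $[-1,1]$. Along each coordinate line we thus have a self-adjoint holomorphic family of type (A), and its eigenvalues can be arranged in analytic branches \cite[Theorem VII.3.9]{Ka}. We write $\partial_\alpha=\partial/\partial\xi_\alpha$. The operators $\partial_\alpha H_\xi$ and $\partial_\alpha^2H_\xi$ are uniformly bounded from $H^2$ to $L^2$.

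Set
\[
\mu_k:=\lambda_k^2,\qquad \tilde\phi_k:=\cU_\xi\phi_k,\qquad f_k:=(\partial_\nu\phi_k)\circ\Phi_\xi|_Y,\qquad F_k:=\partial_\nu\tilde\phi_k|_Y.
\]
The functions $|f_k|$ and $|F_k|$ are comparable pointwise. By the min-max principle, $\mu_k$ is continuous in $\xi$ and comparable to $k^{2/n}$. Schauder estimates and Rellich's identity $2\mu_k=\int_{Y_\xi}(x\cdot\nu)|\partial_\nu\phi_k|^2$ give, for $k\geq2$,
\begin{equation}\label{basic}
\|\phi_k\|_{C^3(\overline{\Omega}_\xi)}\leq k^C,\qquad \|f_k\|_{L^2(Y)}\geq c.
\end{equation}

\subsection{Hadamard's formula}
Let $X_\alpha:=Z_\alpha\circ\Phi_\xi^{-1}$ and $L_\alpha:=X_\alpha\cdot\nabla+\frac12\dv X_\alpha$. There is a function $w_\xi\geq c$ on $Y$, bounded in $C^1$ and independent of $\alpha$, such that
\begin{equation}\label{weight}
\int_{Y_\xi}(X_\alpha\cdot\nu)\,h\,dS=\int_Ye_\alpha w_\xi\,(h\circ\Phi_\xi)\,dS .
\end{equation}
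We have $\partial_\alpha\cU_\xi=\sigma_\alpha\cU_\xi L_\alpha$. Therefore, as differential operators,
\begin{equation}\label{Hdot}
\partial_\alpha H_\xi=\sigma_\alpha\,\cU_\xi[\Delta,L_\alpha]\cU_\xi^{-1},\qquad\text{and}\qquad[\Delta,L_\alpha]\phi_i=(\Delta+\mu_i)L_\alpha\phi_i.
\end{equation}
On $Y_\xi$ we have $L_\alpha\phi_i=(X_\alpha\cdot\nu)\partial_\nu\phi_i$, so Green's formula gives
\begin{equation}\label{hadamard}
m^\alpha_{il}:=\langle(\partial_\alpha H_\xi)\tilde\phi_i,\tilde\phi_l\rangle
=-\sigma_\alpha\langle w_\xi f_if_l,e_\alpha\rangle+\sigma_\alpha(\mu_i-\mu_l)\langle L_\alpha\phi_i,\phi_l\rangle .
\end{equation}

\begin{lem}\label{simple}
For almost every $\xi$, all eigenvalues are simple.
\end{lem}

\begin{proof}
Each $\mu_i$ is Lipschitz along coordinate lines. Hence, for almost every $\xi$, all the partial derivatives $\partial_\alpha\mu_i$ exist. Fix such a $\xi$ and an eigenspace. The slopes of the branches passing through its eigenvalue are the eigenvalues of the compression of $\partial_\alpha H_\xi$ to this eigenspace. The minimum of these branches is differentiable, so the slopes agree and the compression is scalar.

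If the eigenspace contained $\phi_k$ and $\phi_{k+1}$, then \eqref{hadamard}, applied for all $\alpha$, would give $f_k^2=f_{k+1}^2$ and $f_kf_{k+1}=0$. Then $f_k=0$, which contradicts Rellich's identity.
\end{proof}

\subsection{The probability of a small gap}

\begin{lem}\label{gaplem}
For $k\geq2$ and $0<\delta\leq1$,
\[
\PP(\mu_{k+1}-\mu_k\leq\delta)\leq\delta\,k^{Cs(k)}.
\]
\end{lem}

\begin{proof}
Write $\gamma=\mu_{k+1}-\mu_k$. Fix $\alpha$ and all coordinates except $t=\xi_\alpha$. By Lemma \ref{simple}, on almost every such line no two analytic branches coincide. The first $k+2$ eigenvalues are then simple except at finitely many $t\in[-1,1]$.

For $j\leq k+1$, let $S_j=\mu_1+\dots+\mu_j$. Away from the exceptional points, second order perturbation theory gives
\[
S_j'=\sum_{i\leq j}m^\alpha_{ii},\qquad
S_j''=\sum_{i\leq j}\langle(\partial_\alpha^2H_\xi)\tilde\phi_i,\tilde\phi_i\rangle-2\sum_{i\leq j<l}\frac{(m_{il}^\alpha)^2}{\mu_l-\mu_i}.
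\]
Near an exceptional point, $S_j$ is the minimum of finitely many analytic functions, so $S_j'$ can only jump downward. Thus, with $K=k^C$, we have $|S_j'|\leq K$ and, in the sense of measures,
\[
S_j''\leq K-\frac{2(m^\alpha_{j,j+1})^2}{\mu_{j+1}-\mu_j}.
\]
It follows that $S_j'$ has total variation at most $6K$ on $[-1,1]$ and that $\int(m^\alpha_{k,k+1})^2\gamma^{-1}dt\leq2K$.

Since $\gamma=S_{k+1}-2S_k+S_{k-1}$, the supremum and the total variation of $\gamma'$ are $O(K)$. Integration by parts gives
\[
\int_{\{\gamma\leq\delta\}}(\gamma')^2\,dt=\int_{-1}^1\big(\min(\gamma,\delta)\big)'\,\gamma'\,dt\leq CK\delta .
\]
Integrating in the remaining coordinates, we obtain
\begin{equation}\label{line}
\int_{\{\gamma\leq\delta\}}\big((\partial_\alpha\gamma)^2+(m^\alpha_{k,k+1})^2\big)\,d\PP\leq k^C\delta .
\end{equation}

We now show that these derivatives cannot all be small. Put
\[
h_1=w_\xi(f_k^2-f_{k+1}^2),\qquad h_2=2w_\xi f_kf_{k+1}.
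\]
Then $h_1^2+h_2^2=w_\xi^2(f_k^2+f_{k+1}^2)^2$. By \eqref{basic}, $\|h_1\|_{L^2}^2+\|h_2\|_{L^2}^2\geq c$ and $\|h_i\|_{C^1}\leq k^C$. So \eqref{tail} provides $J=k^C$, independent of $\xi$, with
\begin{equation}\label{nondeg}
\sum_{|\alpha|\leq J}\big(\langle h_1,e_\alpha\rangle^2+\langle h_2,e_\alpha\rangle^2\big)\geq c/2.
\end{equation}
By \eqref{hadamard},
\[
\sigma_\alpha\langle h_1,e_\alpha\rangle=\partial_\alpha\gamma,\qquad \sigma_\alpha|\langle h_2,e_\alpha\rangle|\leq2|m^\alpha_{k,k+1}|+k^C\gamma.
\]
Integrating \eqref{nondeg} over $\{\gamma\leq\delta\}$ and using \eqref{line}, we find
\[
\PP(\gamma\leq\delta)\leq k^C\delta\sum_{|\alpha|\leq J}\sigma_\alpha^{-2}\leq Ck^C\delta J^{1+2s(J)}.
\]
The lemma follows from \eqref{spower}.
\end{proof}

By the Borel--Cantelli lemma, there is $C_0\ge1$ such that almost surely
\begin{equation}\label{asgap}
\min_{l\neq k}|\mu_l-\mu_k|\geq M_{C_0}(k)^{-1}\qquad\text{for all large }k.
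\end{equation}

\section{Lower bounds for normal derivatives: Proof of Theorem \ref{t1}}\label{boundary}

\subsection{Facing pairs}
Say that distinct points $p,q\in Y$ \emph{see each other} if the open segment between them lies in $\Omega$ and is transversal to $Y$ at both ends. This is an open condition on $(p,q)$. A pair $(P,P')$ of nonempty open subsets of $Y$ is a \emph{facing pair} if every point of $\overline P$ sees every point of $\overline{P'}$.

\begin{lem}\label{cover}
There are finitely many facing pairs $(P_i,P_i')$ such that the sets $W_i=P_i\cup P_i'$ cover $Y$, and the graph that joins $i$ to $l$ whenever $W_i\cap W_l\neq\emptyset$ is connected.
\end{lem}

\begin{proof}
Let $p\in Y$. By Sard's theorem, almost every ray from $p$ is transversal to $Y$ wherever it meets it. Following such a ray into $\Omega$, we find a point that sees $p$. By compactness, finitely many facing pairs cover $Y$. The sets $W_i$ meeting a given component of $Y$ then lie in one component of the graph.

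It remains to add finitely many pairs joining the components of $Y$. For this it suffices to show that, whenever $Y=Y'\sqcup Y''$ is a splitting into nonempty unions of components, some $p\in Y'$ sees some $q\in Y''$. Choose $p,q$ to minimize $|p-q|$. The segment between them is normal to $Y$ at both ends, and its interior misses $Y$. The component of $Y$ containing $p$ separates $\R^n$ into two parts, and the connected set $\Omega$ lies in one of them. So does $q\in\overline\Omega$, and hence so does the open segment. The segment therefore starts into $\Omega$ at $p$, and stays in $\Omega$ until it reaches $q$.
\end{proof}

Fix these pairs. By compactness we can choose $\ep_0$ so small that $\Phi_\xi(p)$ and $\Phi_\xi(q)$ see each other in $\Omega_\xi$ for all $\xi$, all $i$, and all $(p,q)\in\overline{P_i}\times\overline{P_i'}$. From now on, $(P,P')$ denotes one of the pairs $(P_i,P_i')$ or $(P_i',P_i)$.

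\subsection{A focused beam}
Write $x=(x',x_n)$. For $2\leq\tau\leq\lambda$, let
\begin{equation}\label{beam}
v(x):=\int_{S^{n-1}}e^{i\lambda x\cdot\omega+\tau(\omega_n-1)}\,d\omega .
\end{equation}
This is a spherical wave with a complex centre, a device that goes back to Deschamps \cite{De}. It satisfies $(\Delta+\lambda^2)v=0$, and its derivatives of order $m$ are bounded by $C\lambda^m$.

\begin{lem}\label{beamlem}
Fix $D>0$ and $0<\kappa<1$. If $\tau/\lambda\leq|x|\leq D$ and $|x'|\geq\kappa|x|$, then
\begin{equation}\label{beamdecay}
|v(x)|+|\nabla v(x)|\leq C\lambda^2e^{-\kappa^2\tau/4}.
\end{equation}
If $\tau/\lambda\leq\rho\leq D$, then
\begin{equation}\label{beamflux}
\Im\int_{|x'|<\rho}(\bar v\,\partial_{x_n}v)(x',0)\,dx'\geq c\lambda^{-3n}-C\lambda^2e^{-2\tau}.
\end{equation}
\end{lem}

\begin{proof}
The entire function $\Psi(z)=\int_{S^{n-1}}e^{\sqrt z\,\omega_1}d\omega$ has positive Taylor coefficients, and $|\Psi(z)|+|\Psi'(z)|\leq Ce^{|\Re\sqrt z|}$. With $y=\lambda x$, we have
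\[
v(x)=e^{-\tau}\Psi(z),\qquad z=\tau^2-|y|^2+2i\tau y_n .
\]
Write $\sqrt z=a+ib$ with $a\geq0$. Then $a^2-b^2=\tau^2-|y|^2$ and $ab=\tau y_n$, so
\[
(\tau^2-a^2)(\tau^2+b^2)=\tau^2|y'|^2 .
\]
Hence $a\leq\tau$ and $|b|\leq|y|$. If $|y|\geq\tau$ and $|y'|\geq\kappa|y|$, we get $\tau^2-a^2\geq\kappa^2\tau^2/2$, and so $\tau-a\geq\kappa^2\tau/4$. This proves \eqref{beamdecay}.

On $x_n=0$,
\[
\Im(\bar v\,\partial_{x_n}v)=2\tau\lambda e^{-2\tau}(\Psi\Psi')(\tau^2-|y|^2).
\]
This is nonnegative for $|y|\leq\tau$, and is $O(\lambda^2e^{-2\tau})$ for $|y|\geq\tau$. For $|y|\leq1$, both $\Psi$ and $\Psi'$ are at least $c\tau^{-n}e^\tau$, as one sees by pairing $\omega$ with $-\omega$ and keeping only the cap $\omega_1\geq1-1/\tau$. This proves \eqref{beamflux}.
\end{proof}

\subsection{Propagation of smallness}
We use the following case of \cite[Theorem 5.1]{LM}. Let $\dv(\mathsf A\nabla u)=0$ in a bounded domain $G\subset\R^d$, where $\mathsf A$ is real, symmetric, uniformly elliptic and Lipschitz. Let $K\subset G$ be compact, and let $S\subset K$ be a subset of a hyperplane with $(d-1)$-dimensional measure at least $m>0$. Then
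\begin{equation}\label{LM}
\sup_K|\nabla u|\leq C\big(\sup_S|\nabla u|\big)^\theta\big(\sup_G|\nabla u|\big)^{1-\theta},
\end{equation}
where $C$ and $\theta\in(0,1)$ depend only on $G$, $K$, $m$ and the ellipticity and Lipschitz constants. As in \cite{BM,BZ}, a reflection turns this into an estimate at the boundary.

\begin{lem}\label{small}
There are $r_0,C>0$ and $\theta\in(0,1)$ with the following property. Let $p\in Y_\xi$, $0<r\leq r_0$ and $\Gamma=Y_\xi\cap B(p,r)$. Let $W\in C^1(\overline\Omega_\xi\times\R)$ be harmonic in $\Omega_\xi\times\R$ and vanish on $(Y_\xi\cap B(p,4r))\times\R$. If $S\subset\Gamma$ has at least half the measure of $\Gamma$, then
\[
\sup_{\Gamma\times\{0\}}|\nabla W|\leq C\Big(\sup_{S\times[-r,r]}|\nabla W|\Big)^\theta\Big(\sup_{\Omega_\xi\times[-4r,4r]}|\nabla W|\Big)^{1-\theta}.
\]
\end{lem}

\begin{proof}
In boundary normal coordinates $(y',y_n)$ centred at $p$, the metric on $\Omega_\xi\times\R$ has the form $dt^2+dy_n^2+g_{ij}(y)dy_i'dy_j'$, with $g_{ij}(0)=\delta_{ij}$. Extend $g_{ij}$ evenly and $W$ oddly in $y_n$. The extension solves a divergence form equation with uniformly Lipschitz coefficients in $\{|y'|<2r,\ |y_n|<2r,\ |t|<4r\}$. Rescale by $r$, and apply \eqref{LM} to its real and imaginary parts.
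\end{proof}

\subsection{Scattering between facing patches}
The next lemma is the heart of the argument. It says that if an eigenfunction is present on $P$ but nearly absent from $Q\subset P'$, then some perturbation of the boundary makes it appear on $Q$ to first order.

\begin{lem}\label{key}
Let $Q\subset P'$ be open and nonempty. There are $C_*$ and $k_0$ with the following property. Suppose that $k\geq k_0$, that $k\leq T\leq\exp(k^{1/(2n)})$, and that $\xi$ satisfies
\begin{equation}\label{hyp}
\min_{l\neq k}|\mu_l-\mu_k|\geq T^{-1},\qquad\sup_P|f_k|\geq T^{-1}.
\end{equation}
If $\|F_k\|_{L^2(Q)}\leq T^{-C_*}$, then there is $\alpha$ such that
\[
|\alpha|\leq T^{C_*},\qquad\|\partial_\alpha F_k\|_{L^2(Q)}\geq\sigma_\alpha T^{-C_*}.
\]
\end{lem}

\begin{proof}
We drop the index $k$ and put $\eta=T^{-C_*}$. No constant below depends on $C_*$, which is chosen at the end, followed by $k_0$. Since $T\geq k_0$, multiplicative constants can be absorbed in powers of $T$. Note that $\lambda\leq T$, and that $(\log T)/\lambda\to0$ as $k\to\infty$.

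\smallskip
\emph{Step 1: a solution with boundary data on $Q_\xi$.}
Choose $p\in\Phi_\xi(\overline P)$ with $|\partial_\nu\phi(p)|\geq T^{-1}$, and let $q$ be the image under $\Phi_\xi$ of a fixed point of $Q$. Take Euclidean coordinates with $p=0$ and $q$ on the positive $x_n$ axis. By transversality and compactness, there is $\rho>0$, independent of $p$ and $\xi$, such that $\Omega_\xi$ contains a cylinder
\[
\cC=\{|x'|<\rho,\ b_-(x')<x_n<b_+(x')\}
\]
whose bottom $\Sigma_-$ lies in $Y_\xi$ and whose top $\Sigma_+$ lies in $Q_\xi$. Here $b_-(0)=0$, $b_+\geq c$, and the functions $b_\pm$ are uniformly bounded in $C^6$.

Let $v$ be the beam \eqref{beam} with $\tau=C_1\log T$, where $C_1$ will be fixed in Step 2, and put $r=\tau/\lambda$. Take $\zeta\in C_c^\infty(\{|x'|<\rho\};[0,1])$ with $\zeta=1$ for $|x'|\leq\rho/2$. Define $\beta=\zeta v$ on $\Sigma_+$ and $\beta=0$ on the rest of $Y_\xi$. Since $\mu$ is simple, there is a unique $E$ such that
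\begin{equation}\label{E}
(\Delta+\mu)E=c_0\phi,\qquad E|_{Y_\xi}=\beta,\qquad\int_{\Omega_\xi}E\phi=0,
\end{equation}
where $c_0=-\int_{Y_\xi}\beta\,\partial_\nu\phi$. In particular $|c_0|\leq C\eta$. We have $\|\beta\|_{C^3}\leq C\lambda^3$. Subtracting an extension of $\beta$, and using the gap in \eqref{hyp} and then Schauder estimates, we get
\begin{equation}\label{Ebound}
\|E\|_{C^2(\overline\Omega_\xi)}\leq T^{C},
\end{equation}
with $C$ independent of $C_1$.

\smallskip
\emph{Step 2: $E$ reaches $p$.}
For some fixed $\kappa>0$, the estimate \eqref{beamdecay} applies at all points of a fixed ball with $|x'|\geq\rho/2$, and also on $\Sigma_-\setminus B(0,r)$. At these points $|v|+|\nabla v|\leq T^{3-\kappa^2C_1/4}$. The vector field $\Im(\bar v\nabla v)$ is divergence free. Integrating over $\{|x'|<\rho,\ 0<x_n<b_+(x')\}$ and using \eqref{beamflux}, we obtain, for $C_1$ large,
\begin{equation}\label{topflux}
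I:=\Im\int_{\Sigma_+}\bar v\,\partial_\nu v\,dS\geq T^{-3n-1}.
\end{equation}
On the other hand, $E$ carries no flux, because by \eqref{E}
\begin{equation}\label{real}
\int_{\Sigma_+}\bar\beta\,\partial_\nu E\,dS=\int_{\Omega_\xi}\big(|\nabla E|^2-\mu|E|^2\big)\in\R .
\end{equation}
Green's formula on $\cC$ reads
\[
\int_{\partial\cC}(\bar v\,\partial_\nu E-E\,\partial_\nu\bar v)\,dS=c_0\int_\cC\phi\bar v=O(\eta).
\]
Up to errors of size $T^{C-\kappa^2C_1/4}$, we may discard the lateral side of $\cC$ and $\Sigma_-\setminus B(0,r)$, and replace the integrand on $\Sigma_+$ by $\bar\beta\,\partial_\nu E-v\,\partial_\nu\bar v$. Also, $E=0$ on $\Sigma_-$. Taking imaginary parts and using \eqref{real}, we get
\[
I\leq C\sup_\Gamma|\partial_\nu E|+C\eta+T^{C-\kappa^2C_1/4},\qquad\Gamma:=Y_\xi\cap B(p,r).
\]
Fix $C_1$ so large that \eqref{topflux} holds and the last term is at most $T^{-3n-2}$. If $C_*\geq3n+2$, it follows that
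\begin{equation}\label{reach}
\sup_\Gamma|\partial_\nu E|\geq T^{-3n-2}.
\end{equation}
From here on, constants may depend on $C_1$.

\smallskip
\emph{Step 3: $E$ and $\phi$ overlap.}
Let $b^2=\sup_\Gamma|\partial_\nu\phi\,\partial_\nu E|$, with $b\ge0$. At each point of $\Gamma$ one of the two factors has modulus at most $b$. So one of them has modulus at most $b$ on a set $S\subset\Gamma$ of at least half the measure. The functions
\[
W_1=\phi(x)e^{\lambda t},\qquad W_2=\Big(E(x)-\frac{c_0t}{2\lambda}\phi(x)\Big)e^{\lambda t}
\]
are harmonic on $\Omega_\xi\times\R$ and vanish on the boundary near $\{p\}\times\R$. For $|t|\leq4r$ we have $e^{\lambda|t|}\leq T^{4C_1}$, so their gradients are at most $T^C$ there.

Apply Lemma \ref{small} to $W_1$ if the first factor is small on $S$, and to $W_2$ otherwise. Using $|\partial_\nu\phi(p)|\geq T^{-1}$ in the first case and \eqref{reach} in the second, we get
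\[
T^{-3n-2}\leq T^C(b+\eta)^\theta .
\]
Hence $b+\eta\geq2T^{-C}$ for a new constant $C$. If $C_*\ge C$, then $b\geq T^{-C}$.

The function $h=w_\xi\,(\partial_\nu\phi\,\partial_\nu E)\circ\Phi_\xi$ on $Y$ therefore satisfies $\sup|h|\geq T^{-C}$. By \eqref{basic} and \eqref{Ebound}, $\|h\|_{C^1}\leq T^C$, and so $\|h\|_{L^2}\geq T^{-C}$. By \eqref{tail} and \eqref{weight}, there are a constant $C_2$ and an index $\alpha$ with
\begin{equation}\label{coef}
|\alpha|\leq T^{C_2},\qquad\Big|\int_{Y_\xi}(X_\alpha\cdot\nu)\,\partial_\nu\phi\,\partial_\nu E\,dS\Big|\geq T^{-C_2}.
\end{equation}

\smallskip
\emph{Step 4: differentiating the eigenfunction.}
Set
\[
u=\sigma_\alpha^{-1}\cU_\xi^{-1}\partial_\alpha\tilde\phi\in H^2(\Omega_\xi)\cap H_0^1(\Omega_\xi),\qquad\dot\phi=u-L_\alpha\phi .
\]
Differentiating $H_\xi\tilde\phi=\mu\tilde\phi$ and using \eqref{Hdot}, we find
\[
(\Delta+\mu)\dot\phi=-\sigma_\alpha^{-1}(\partial_\alpha\mu)\phi,\qquad\dot\phi|_{Y_\xi}=-(X_\alpha\cdot\nu)\partial_\nu\phi .
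\]
Both $u$ and $L_\alpha\phi$ are orthogonal to $\phi$, and so is $E$. The interior terms in Green's formula for $\dot\phi$ and $E$ thus vanish, leaving
\begin{equation}\label{dual}
\int_{Y_\xi}(X_\alpha\cdot\nu)\,\partial_\nu\phi\,\partial_\nu E\,dS=-\int_{\Sigma_+}\beta\,\partial_\nu u\,dS+\int_{\Sigma_+}\beta\,\partial_\nu L_\alpha\phi\,dS .
\end{equation}
The first term on the right is bounded by $C\sigma_\alpha^{-1}\|\partial_\alpha F\|_{L^2(Q)}$.

For the second term, note that $\phi=\Delta\phi=0$ on $Y_\xi$. Hence on $Y_\xi$, for tangent vectors $V$,
\[
\nabla\phi=(\partial_\nu\phi)\nu,\quad\nabla^2\phi(V,\nu)=V(\partial_\nu\phi),\quad\nabla^2\phi(\nu,\nu)=-(\dv\nu)\partial_\nu\phi.
\]
So $\partial_\nu L_\alpha\phi$ is a first order tangential operator applied to $\partial_\nu\phi$. After an integration by parts on $\Sigma_+$, the second term is bounded by
\[
C\|X_\alpha\|_{C^1}\|\beta\|_{C^1}\|F\|_{L^2(Q)}\leq T^{7C_2+2}\eta.
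\]
Comparing \eqref{coef} with \eqref{dual} and taking $C_*$ large proves the lemma.
\end{proof}

\begin{lem}\label{prob}
Let $Q$, $k$ and $T$ be as in Lemma \ref{key}. For $\delta>0$, the probability that \eqref{hyp} holds and $\|F_k\|_{L^2(Q)}\leq\delta$ is at most $\delta\,T^{Cs(T)}$.
\end{lem}

\begin{proof}
We may assume $\delta\leq T^{-C_*}$, since otherwise the bound is trivial for $C\ge C_*$. By Lemma \ref{key} and \eqref{spower}, the event is the union over $|\alpha|\leq T^{C_*}$ of its subsets $\mathcal B_\alpha$ on which
\[
\|\partial_\alpha F_k\|_{L^2(Q)}\geq d:=T^{-Cs(T)}.
\]
Fix $\alpha$ and all coordinates except $t=\xi_\alpha$, and let $t_1\in\mathcal B_\alpha$. Consider the Riesz projection for the circle of radius $1/(2T)$ around $\mu_k(t_1)$. By \eqref{hyp} and a Neumann series, it is holomorphic for complex $t$ with $|t-t_1|\leq T^{-C}$, and has norm at most $T^C$ from $L^2$ to $H^2$ there. By Cauchy's estimates and the trace theorem, there is $K=T^C$ such that, for real $t$ with $|t-t_1|\leq1/K$, the eigenvalue $\mu_k$ stays simple and an analytic choice of $\tilde\phi_k$ satisfies $\|\partial_t^2F_k\|_{L^2(Q)}\leq K$.

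If $t_2\in\mathcal B_\alpha$ and $|t_2-t_1|\leq d/K$, Taylor's formula gives
\[
2\delta\geq\|F_k(t_2)-F_k(t_1)\|_{L^2(Q)}\geq\tfrac12d\,|t_2-t_1| .
\]
Thus $\mathcal B_\alpha$ meets each interval of length $d/K$ in a set of diameter at most $4\delta/d$. It follows that $\PP(\mathcal B_\alpha)\leq C\delta K/d^2$. Summing over $\alpha$ proves the lemma.
\end{proof}

\subsection{Completion of the proof}
For nonempty open sets $V,Q\subset Y$, write $V\to Q$ if for every $C$ there is $C'$ such that, almost surely, for all large $k$,
\[
\sup_V|f_k|\geq M_C(k)^{-1}\quad\Longrightarrow\quad\|f_k\|_{L^2(Q)}\geq M_{C'}(k)^{-1}.
\]
This relation is transitive and is preserved when $Q$ is enlarged. If $V_1\to Q$ and $V_2\to Q$, then $V_1\cup V_2\to Q$.

We claim that $P\to Q$ for every nonempty open $Q\subset P'$. We may assume $C\geq C_0$. Put $T=M_C(k)$. Since $s(k)=O(\log\log k)$, we have $k\leq T\leq\exp(k^{1/(2n)})$ for large $k$. By \eqref{spower}, $s(T)=O(s(k))$, so the bound in Lemma \ref{prob} is at most $\delta M_{C''}(k)$ for some $C''$. Take $\delta=k^{-2}M_{C''}(k)^{-1}$. The claim follows from the Borel--Cantelli lemma and \eqref{asgap}.

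For such a $Q$ we also have $P'\to P\to Q$. Hence $W_i\to Q$ for every open set $Q$ that meets $W_i$. In particular, $W_i\to W_l$ whenever these two sets intersect. Lemma \ref{cover} now gives $W_i\to Q$ for every $i$ and every nonempty open $Q$, and therefore $Y\to Q$. By \eqref{basic}, $\sup_Y|f_k|\geq c$. So, almost surely,
\[
\|f_k\|_{L^2(Q)}\geq M_{C'}(k)^{-1}\qquad\text{for all large }k.
\]
Finally, $k\leq\lambda_k^{n+1}$ for large $k$. By \eqref{spower}, the last estimate and \eqref{asgap} imply Theorem \ref{t1}. \qed

\section{The exterior problem: Proof of Theorem \ref{t2}}\label{exterior}

Choose $\varrho$ so that the obstacle lies in $B(0,\varrho/4)$. We take $\ep_0$ small enough that the perturbed obstacles lie in $B(0,\varrho/2)$. In this section and the next, $A$ denotes constants that may depend on $\xi$.

\subsection{Functions with compact support}
Apply Theorem \ref{t1} to the connected domain $\Omega'=\Omega\cap B(0,14\varrho)$, with $Q$ the outer sphere. The parameters for $\Omega'$ are $(\xi,\xi')$, where $\xi'$ perturbs the sphere. By Fubini's theorem, for almost every $\xi$ there is a $\xi'$ for which the conclusion of Theorem \ref{t1} holds. Fix such a pair. For small $\ep_0$, the perturbed domain coincides with $\Omega_\xi$ inside $B(0,13\varrho)$.

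\begin{lem}\label{hautus}
There is $C$ such that, for all large $\lambda$ and all $u\in H^2(\Omega_\xi)\cap H_0^1(\Omega_\xi)$ supported in $B(0,12\varrho)$,
\[
\|u\|_{L^2}\leq M_C(\lambda)\|(\Delta+\lambda^2)u\|_{L^2}.
\]
\end{lem}

\begin{proof}
View $u$ as a function on the perturbed bounded domain. Let $\mu_k$ be an eigenvalue nearest to $\lambda^2$. By Weyl's law, $\lambda_k/\lambda\to1$ as $\lambda\to\infty$. Write $u=a\phi_k+u^\perp$ with $u^\perp\perp\phi_k$. The gap estimate in Theorem \ref{t1} and elliptic regularity give
\[
\|u^\perp\|_{H^2}\leq M_C(\lambda)\|(\Delta+\lambda^2)u\|_{L^2}.
\]
On the outer boundary, $a\,\partial_\nu\phi_k=-\partial_\nu u^\perp$. The second estimate in Theorem \ref{t1} then gives $|a|\leq M_C(\lambda)\|u^\perp\|_{H^2}$. The lemma follows after increasing $C$.
\end{proof}

\subsection{Outgoing solutions}
Let $h\in L^2(\Omega_\xi)$ be supported in $B(0,\varrho)$, and put $u=R_\xi(\lambda)h$. The following estimate is of the kind used in \cite{Bu}; we include a proof.

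\begin{lem}\label{outgoing}
Let $\mathcal A=\{10\varrho<|x|<13\varrho\}$ and $N=\|u\|_{L^2(\Omega_\xi\cap B(0,2\varrho))}$. For large $\lambda$,
\[
\|u\|_{L^2(\mathcal A)}^2\leq CN\|h\|_{L^2}+Ce^{-\varrho\lambda}(N+\|h\|_{L^2})^2 .
\]
\end{lem}

\begin{proof}
For $r=|x|\geq\varrho$, expand $u$ in orthonormal spherical harmonics:
\[
u=r^{(1-n)/2}\sum_jc_jw_j(r)\Theta_j(x/r),\qquad w_j(r)=\sqrt{\pi\lambda r/2}\;H^{(1)}_{\ell_j}(\lambda r).
\]
Here $\ell_j$ is the degree of $\Theta_j$ plus $n/2-1$. Computing the flux through a large sphere gives $\lambda\sum|c_j|^2\leq N\|h\|_{L^2}$.

By \cite[\S13.74]{Wa}, $|w_j|\leq1$ if $\ell_j\leq1/2$. If $\ell_j>1/2$, then $|w_j|$ is decreasing, and $|w_j(r)|^2\leq\lambda r(\lambda^2r^2-\ell_j^2)^{-1/2}$ for $\lambda r>\ell_j$. So $|w_j|^2\leq2$ on $\mathcal A$ whenever $\ell_j\leq5\lambda\varrho$.

If $\ell_j>5\lambda\varrho$, then on $[\varrho,3\varrho]$
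\[
(|w_j|^2)''\geq2\Big(\frac{\ell_j^2-1/4}{r^2}-\lambda^2\Big)|w_j|^2\geq\lambda^2|w_j|^2 .
\]
Together with monotonicity, this gives $|w_j(r)|^2\leq|w_j(\varrho)|^2/\cosh(2\varrho\lambda)$ for $r\geq3\varrho$. Summing over $j$,
\[
\|u\|_{L^2(\mathcal A)}^2\leq C\sum_j|c_j|^2+Ce^{-2\varrho\lambda}\|u\|^2_{L^2(\{|x|=\varrho\})}.
\]
By interior elliptic estimates, the last norm is at most $C\lambda(N+\|h\|_{L^2})$.
\end{proof}

\subsection{Completion of the proof}
Take $\chi_0\in C_c^\infty(B(0,12\varrho))$ equal to $1$ on $B(0,11\varrho)$. Interior elliptic estimates give
\[
\|(\Delta+\lambda^2)\chi_0u\|\leq\|h\|+C\lambda\|u\|_{L^2(\mathcal A)}.
\]
By Lemmas \ref{hautus} and \ref{outgoing}, with $M=M_C(\lambda)$,
\[
\|\chi_0u\|\leq C\lambda M\big(\|h\|+\|h\|^{1/2}\|\chi_0u\|^{1/2}+e^{-\varrho\lambda/2}\|\chi_0u\|\big).
\]
Since $\lambda Me^{-\varrho\lambda/2}\to0$, we conclude that for large $\lambda$
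\begin{equation}\label{onecutoff}
\|\chi_0R_\xi(\lambda)h\|\leq C\lambda^2M^2\|h\|,\qquad\supp h\subset B(0,\varrho).
\end{equation}

To pass to general cutoffs, take $\chi_1\in C_c^\infty(B(0,\varrho))$ equal to $1$ near the perturbed obstacle. Let $R_{\mathrm f}$ be the free resolvent on $\R^n$. Then
\begin{equation}\label{glue}
\begin{aligned}
R_\xi(1-\chi_1)&=\big(1-\chi_1-R_\xi[\Delta,\chi_1]\big)R_{\mathrm f},\\
(1-\chi_1)R_\xi&=R_{\mathrm f}\big(1-\chi_1+[\Delta,\chi_1]R_\xi\big).
\end{aligned}
\end{equation}
These identities hold for $\Im\lambda>0$, and hence for real $\lambda>0$ between cutoffs. For $\chi\in C_c^\infty(\R^n)$, we have the standard bound
\begin{equation}\label{free}
\|\chi R_{\mathrm f}(z)\chi\|_{L^2\to H^1}\leq C_\chi,\qquad\Re z\geq\tfrac12,\quad|\Im z|\leq1 .
\end{equation}
The first identity in \eqref{glue}, with \eqref{onecutoff}, bounds $\chi_0R_\xi(\lambda)\chi$ by $A\lambda^2M^2$. The second identity and interior elliptic estimates then bound $\chi R_\xi(\lambda)\chi$ by $A\lambda^3M^2$. On bounded subintervals of $[1,\infty)$, the cutoff resolvent is continuous. This proves Theorem \ref{t2}. \qed

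\section{Resonances and decay: Proof of Theorem \ref{t3}}\label{decay}

Fix $\xi$ and $C$ as in Theorem \ref{t2}, and write $M=M_C$. We may assume that $\chi$ is real and equal to $1$ near $\supp\chi_1$. Put $\mathcal R(z)=\chi R_\xi(z)\chi$.

We use an identity of Vodev \cite{Vo}. Insert $1=\chi_1(2-\chi_1)+(1-\chi_1)^2$ in the resolvent identity and apply \eqref{glue}. After continuation, this gives
\begin{multline*}
\mathcal R(z)-\mathcal R(\lambda)=(z^2-\lambda^2)\mathcal R(z)\chi_1(2-\chi_1)\mathcal R(\lambda)\\
+\big(1-\chi_1-\mathcal R(z)[\Delta,\chi_1]\big)\,\chi\big(R_{\mathrm f}(z)-R_{\mathrm f}(\lambda)\big)\chi\,\big(1-\chi_1+[\Delta,\chi_1]\mathcal R(\lambda)\big).
\end{multline*}
Let $\lambda\geq1$ and $|z-\lambda|\leq1/4$. By \eqref{free} and Cauchy's estimates, the difference of the cutoff free resolvents is $O(|z-\lambda|)$ from $L^2$ to $H^1$. By Theorem \ref{t2} and interior estimates, $\|[\Delta,\chi_1]\mathcal R(\lambda)\|\leq A\lambda M(\lambda)$. So, away from the poles,
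\[
\|\mathcal R(z)\|\leq AM(\lambda)+A\lambda M(\lambda)|z-\lambda|\big(1+\|\mathcal R(z)\|\big).
\]
If $|z-\lambda|\leq(4A\lambda M(\lambda))^{-1}$, the last term can be absorbed, and $\mathcal R(z)$ is bounded by a multiple of $M(\lambda)$. This disc therefore contains no poles, which proves the first assertion after increasing $C$. Cauchy's estimates also give
\begin{equation}\label{deriv}
\|\mathcal R'(\lambda)\|\leq A\lambda M(\lambda)^2,\qquad\lambda\geq1.
\end{equation}

For the second assertion, let $\Lambda\geq2$. The spectral theorem gives
\[
\|\psi(B_\xi/\Lambda)\psi(B_\xi)B_\xi^{-1}\|\leq\Lambda^{-1}.
\]
By Stone's formula, the rest of the operator in Theorem \ref{t3} equals
\[
\frac1{\pi i}\int_1^{2\Lambda}e^{it\lambda}\psi(\lambda)\big(1-\psi(\lambda/\Lambda)\big)\big(\mathcal R(\lambda)-\mathcal R(\lambda)^*\big)\,d\lambda .
\]
One integration by parts and \eqref{deriv} bound its norm by $A\Lambda^2M(2\Lambda)^2/t$. For large $t$, choose $2\Lambda=t^{1/(8s(t)^C)}$. Then $\Lambda\geq2$ and $M(2\Lambda)\leq t^{1/8}$. The total is at most
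\[
2\,t^{-1/(8s(t)^C)}+At^{-1/2}\leq A\,t^{-1/s(t)^{C+1}}.
\]
For bounded $t$ the estimate is trivial. This proves Theorem \ref{t3}. \qed

\end{document}
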